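\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}
\numberwithin{equation}{subsection}

\newcommand{\pp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\lsl}{\mathfrak{sl}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\scD}{\mathcal D}
\newcommand{\ot}{\otimes}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Kdim}{\operatorname{Kdim}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\sr}{\operatorname{sr}}
\newcommand{\GL}{\operatorname{GL}}
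\newcommand{\Mat}{\operatorname{M}}
\newcommand{\E}{\operatorname{E}}

\begin{document}

\title{On projective modules over noetherian algebras and their PI quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for a large class of noetherian algebras over an infinite field, the theorems of Forster--Swan, Serre and Bass hold with bounds to which only the prime quotients satisfying a polynomial identity contribute a dimension term. As an application we solve Serre's problem for twisted group algebras of finitely generated torsion-free nilpotent groups in characteristic $0$: finitely generated projective modules of rank at least two are free.
\end{abstract}

\maketitle

\section*{Introduction}

Conjugacy theorems for infinite dimensional Lie algebras are often theorems about projective modules. If $A$ is an associative algebra, a complete orthogonal system of idempotents in $\Mat_\ell(A)$ acts diagonalizably on $\lsl_\ell(A)$, and it can be conjugated into the diagonal matrices as soon as the corresponding summands of $A^\ell$ are free. This is how Chernousov, Neher and Pianzola \cite{CNP} prove conjugacy of Cartan subalgebras when $A$ is a quantum torus. They first treat fgc quantum tori (those finitely generated over their centre), to which algebraic geometry applies, and then reduce the general case to this one by specialization. Their reduction concerns the particular summands that come from a second Cartan subalgebra, but it points to a general question. To what extent are the projective modules over a noncommutative algebra governed by algebras finite over their centres?

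For a commutative noetherian ring of dimension $d$, the basic theorems on modules are those of Forster--Swan, Serre and Bass \cite{Ba,EE}: a module needs at most $d$ more generators than it needs locally, and projective modules of rank $>d$ split off a free summand and cancel. Warfield \cite{Wa} and Stafford \cite{St2} extended these theorems to noncommutative noetherian rings, with $d$ the Krull dimension. Their bounds are sometimes far too large. Over a Weyl algebra in characteristic $0$, of any dimension, projective modules of rank $\ge2$ are free \cite{St1}, and Stafford's conjecture that finitely generated torsion modules are cyclic has recently been settled in \cite{AMP}. Freeness in rank $\geq 2$ was also proved by Artamonov for quantum polynomials with parameters in general position \cite{Ar1,Ar2}. We show that there is one principle behind these facts: the dimension term comes from the quotients which are generically finite over their centres, and from nothing else.

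We call an algebra {\it admissible} if it satisfies the standard finiteness conditions listed in \ref{adm}. Group algebras of polycyclic-by-finite groups, enveloping algebras, Weyl algebras and quantum tori are admissible. For a prime ideal $\pp$ of $A$ let $Q_\pp$ be the simple artinian quotient ring of $A/\pp$, and put
\[
\rho_\pp(M)=\operatorname{length}(Q_\pp\ot_AM)/\operatorname{length}(Q_\pp).
\]
We say that $\pp$ is {\it PI} if $A/\pp$ satisfies a polynomial identity. Then $Q_\pp$ has finite dimension $m(\pp)^2$ over its centre, and we write $\delta(\pp)$ for the transcendence degree of this centre over the base field.

\medskip
{\bf Main Theorem.} {\it Let $A$ be an admissible algebra over an infinite field. Let $X$ and $M$ be finitely generated $A$-modules with $X$ projective, let $M_0\subset M$ be a submodule, and let $\varphi\colon X\to M$ be a homomorphism with $\varphi(X)+M_0=M$. Assume that every prime ideal $\pp$ with $M_0\not\subset\pp M$ satisfies
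\begin{enumerate}
\item[\rm (i)] $\rho_\pp(X)>\rho_\pp(M)$ if $\pp$ is not PI,
\item[\rm (ii)] $\rho_\pp(X)\ge\rho_\pp(M)+\delta(\pp)/m(\pp)$ if $\pp$ is PI.
\end{enumerate}
Then $\varphi+\psi$ is surjective for some homomorphism $\psi\colon X\to M_0$.}
\medskip

Neither condition can be relaxed in general (Remark \ref{sharp}). The theorem gives the results of Forster--Swan, Serre and Bass with $d$ replaced by the supremum of $1$ and the numbers $\delta(\pp)/m(\pp)$. It also reduces the completion of unimodular columns of length $\ge 3$ to the same problem over a single PI quotient of $A$ (Corollary \ref{reduction}). That quotient can then be studied with the theory of reductive group schemes, and we obtain the following.

\medskip
{\bf Theorem.} {\it Let $A$ be a twisted group algebra of a finitely generated torsion-free nilpotent group over a field of characteristic $0$. Then every finitely generated projective $A$-module of rank $\ge2$ is free.}
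\medskip

The general bounds for such algebras grow with the Hirsch length \cite{BLS,St2}. Rank one has to be excluded, since the group algebra of a non-abelian group of this kind always has a non-free stably free one-sided ideal \cite{St3}. For $\lsl_\ell(A)$ the theorem says that summands of rank one are the only obstruction to conjugacy of systems of idempotents (Corollary \ref{conj}). We make no claim over finite fields or over $\ZZ$.

As in the theorems of Bertini type, we take $\psi=\sum t_i\psi_i$ with central indeterminates $t_i$, and we specialize them at the end. Noetherian induction allows us to work modulo one prime ideal. If it is PI we count dimensions. If it is not, the equation $\sum t_i\psi_i(x)=0$ has so many solutions that every new block of variables raises the codimension of the cokernel, and this can be repeated indefinitely. The use of Ore multiples to cancel unwanted terms goes back to \cite{St1}, and the use of the reverse lexicographic order to add variables is familiar from commutative algebra.

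\medskip
{\em Notation.} Throughout $k$ is an infinite field, algebras are associative and unital, and modules are left modules. We write $t=(t_1,\dots,t_n)$ for central indeterminates, $N[t]=N\ot_kk[t]$, and $N(t)=N\ot_{k[t]}k(t)$ if $N$ is a $k[t]$-module. The unit ideal has infinite height. Our general reference for noetherian rings is \cite{MR}.

\medskip
{\em Structure of the paper.} Section 1 contains the facts on noetherian algebras that we need, including a criterion in terms of leading coefficients. Section 2 treats PI primes. Sections 3 and 4 treat the remaining primes and are the heart of the paper. The Main Theorem is proved in Section 5. Its general consequences are drawn in Section 6, and Section 7 is devoted to group algebras and conjugacy.

\section{Some results on noetherian algebras}

\subsection{Admissible algebras}\label{adm}
A finitely generated $k$-algebra $A$ is {\em admissible} if
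\begin{enumerate}
\item[(A1)] $A\ot_kK$ is left and right noetherian for every field extension $K/k$;
\item[(A2)] the left Krull dimension $d=\Kdim A$ is finite;
\item[(A3)] for every $n$ and every finitely generated $A[t_1,\dots,t_n]$-module $N$ there exists $0\ne f\in k[t]$ such that $N_f$ is free over $k[t]_f$.
\end{enumerate}
These conditions pass to quotients. They hold for the algebras named in the Introduction: see \cite[Ch.~1 and 6]{MR} for (A1) and (A2), and \cite[\S9.4]{MR} for the generic freeness (A3).

Let $\pp$ be a PI prime and $B=A/\pp$. By the theorems of Posner, Artin--Procesi and Artin--Tate \cite[Ch.~13]{MR} there is a central $0\ne z\in B$ such that $B_z$ is an Azumaya algebra of rank $m(\pp)^2$ over a finitely generated commutative $k$-domain $Z$ of dimension $\delta(\pp)$. In particular $\delta(\pp)\le d$. If $\pp$ is not PI, then $Q_\pp$ has infinite dimension over its centre.

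\begin{lemma}\label{centre}
Let $B$ be a prime admissible algebra with quotient ring $Q$, let $F$ be the centre of $Q$, and let $\bar F$ be an algebraic closure of $F$. Then $F$ is a finitely generated field extension of $k$, and $\bar Q=Q\ot_F\bar F$ is simple artinian.
\end{lemma}

\begin{proof}
The ring $Q\ot_kF$ is a localization of $B\ot_kF$, hence noetherian. It is free over its central subring $F\ot_kF$, which is therefore noetherian too. An intermediate field $k\subset F'\subset F$ is determined by the kernel of $F\ot_kF\to F\ot_{F'}F$. So the intermediate fields satisfy the ascending chain condition, and $F/k$ is finitely generated.

The simple ring $\bar Q$ is noetherian, being a quotient of a localization of $B\ot_k\bar F$. It is a directed union of simple artinian rings, hence von Neumann regular. Thus it is artinian.
\end{proof}

\subsection{Leading coefficients}\label{lead}
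We order the monomials in $t_1,\dots,t_n$ by the graded reverse lexicographic order. Thus $\mu>\nu$ if $\deg\mu>\deg\nu$, or if the degrees agree and $\mu$ has the smaller exponent in the last variable where the exponents differ. Each monomial has only finitely many predecessors.

Let $Y$ be a module over an algebra $B$, and let $U\subset Y[t]$ be a $B[t]$-submodule. For a monomial $\mu$ we put
\[
L_\mu(U)=\{y\in Y: U\text{ contains an element }y\mu+(\text{terms with smaller monomials})\}.
\]
This is a submodule of $Y$, and $L_\mu(U)\subset L_{\mu\nu}(U)$.

\begin{lemma}\label{criterion}
Let $B$ be admissible with $\Kdim B\le d$, let $J$ be an ideal of $B$, and let $Y$ be finitely generated. Suppose that $\fm\subset k[t]$ is a monomial ideal of height $\ge d+1$ and that $JY\subset L_\mu(U)$ for all monomials $\mu\in\fm$. Put $C=Y[t]/U$. Then $J$ annihilates every simple quotient of the $B\ot_k k(t)$-module $C(t)$.
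\end{lemma}

\begin{proof}
Call a module {\em $J$-torsion} if each of its elements is killed by a power of $J$. These modules form a Serre subcategory, and we let $\kappa$ be the Krull dimension relative to it. Explicitly, $\kappa(N)=-1$ if $N$ is $J$-torsion, and for $e\geq 0$ we have $\kappa(N)\le e$ if in every descending chain of submodules of $N$ almost all factors have $\kappa\le e-1$. As usual $\kappa(N)=\max\{\kappa(N'),\kappa(N/N')\}$ for $N'\subset N$. Also $\kappa\le\Kdim$, and central localization does not increase $\kappa$.

We first show $\kappa(C)\le n-1$. The order on monomials filters $C$, with
\[
\gr C=\textstyle\bigoplus_\mu\big(Y/L_\mu(U)\big)\mu .
\]
The submodule $J\gr C$ is a finitely generated module over $B[t]/\fm B[t]$. If it is not zero, then by Noether normalization it is finitely generated over a polynomial ring over $B$ in at most $n-d-1$ variables. Hence $\Kdim(J\gr C)\le n-1$ by \cite[\S6.5]{MR}, and so $\kappa(\gr C)\le n-1$.

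For submodules $C_1\subset C_2\subset C$ we have $\kappa(C_2/C_1)\le\kappa(\gr C_2/\gr C_1)$. Indeed, if the right-hand side is $-1$, then every element of $C_2/C_1$ lies in a $B$-submodule having a finite filtration with $J$-torsion factors. The general case follows by induction, applying $\gr$ to a descending chain. Thus $\kappa(C)\le n-1$.

Now let $S$ be a simple quotient of $C(t)$ with $JS\ne0$, so that $JS=S$. Let $N\neq 0$ be the image of $C$ in $S$. It is torsion-free over $k[t]$, and $(N/JN)(t)=0$. By (A3) there is $0\ne f\in k[t]$ such that $N_f=JN_f$ and $N_f$ is free over $k[t]_f$. After a translation of the variables we may assume $f(0)\ne0$. Put $N_i=N_f/(t_1,\dots,t_i)N_f$. The module $N_n$ is non-zero, is finitely generated over $B$, and equals $JN_n$. So $\kappa(N_n)\ge0$. By freeness, all factors of the chain $N_i\supset t_{i+1}N_i\supset t_{i+1}^2N_i\supset\cdots$ are isomorphic to $N_{i+1}$. Hence $\kappa(N_i)\ge n-i$, computed over $B[t]_f$. We get $\kappa(C)\ge\kappa(N)\ge n$, a contradiction.
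\end{proof}

\section{Families of homomorphisms and PI primes}

\subsection{Families}\label{fam}
Let $X,M,M_0,\varphi$ be as in the Main Theorem, and put $H=\Hom_A(X,M_0)$. A {\em family} is a finite sequence $\Psi=(\psi_1,\dots,\psi_n)$ in $H$, with repetitions allowed. We attach the variable $t_i$ to $\psi_i$ and put
\[
\psi_t=\textstyle\sum_it_i\psi_i,\qquad C(\Psi)=\operatorname{coker}\big(\varphi+\psi_t\colon X[t]\to M[t]\big).
\]
Up to renaming the variables, $C(\Psi)$ does not depend on the order of the $\psi_i$. We write $\Psi\supset\Psi_0$ if $\Psi$ is obtained from $\Psi_0$ by adding further members.

In Sections 2--4 the algebra is prime. We denote it by $B$, and we write $\rho$, $m$, $\delta$ for the invariants of its zero ideal.

\begin{proposition}\label{PI}
Assume that $B$ is PI and $\rho(X)\ge\rho(M)+\delta/m$. Then there are a non-zero ideal $J$ of $B$ and a family $\Psi_0$ such that, for all $\Psi\supset\Psi_0$, the ideal $J$ annihilates every simple quotient of $C(\Psi)(t)$.
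\end{proposition}

\begin{proof}
Choose $z$ and $Z$ as in \ref{adm}. Replacing $z$ by a multiple, we may assume that $X_z$ and $M_z$ are free over $Z$. Let $\Psi_0$ be a family generating the $Z$-module $H_z=\Hom_{B_z}(X_z,(M_0)_z)$, and let $\Psi\supset\Psi_0$ have $n$ members.

Consider a point $Z\to\Omega$ with $\Omega$ an algebraically closed field. Then $B_z\ot_Z\Omega\simeq\Mat_m(\Omega)$. Under Morita equivalence the fibres of $X$ and $M$ become vector spaces $\Omega^a$ and $\Omega^e$, where $a=m\rho(X)$ and $e=m\rho(M)$. The image of $M_0$ becomes a subspace $E_0\subset\Omega^e$, say of dimension $e_0$. Since $X$ is projective, $\tau\mapsto\psi_\tau$ maps $\Omega^n$ onto $\Hom(\Omega^a,E_0)$.

The space $\varphi^{-1}(E_0)$ has dimension $a-e+e_0$, and $\varphi+\psi_\tau$ is surjective if and only if it maps this space onto $E_0$. Hence the set of $\tau$ for which $\varphi+\psi_\tau$ is not surjective is empty or has codimension $a-e+1\ge\delta+1$. The support of the finitely generated $Z[t]$-module $C(\Psi)_z$ therefore has dimension at most $\delta+n-(\delta+1)=n-1$. It cannot dominate $\operatorname{Spec}k[t]$, so $C(\Psi)_z(t)=0$. We may take $J=zB$.
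\end{proof}

\section{Some preliminaries for primes which are not PI}

\subsection{Setting}\label{setting}
In this section and the next, $B$ is prime and not PI, and $\rho(X)>\rho(M)$. We use the notation of Lemma \ref{centre}. Thus $\bar Q=\Mat_g(\Delta)$ for a division algebra $\Delta$ of infinite dimension over its centre $\bar F$. Put
\[
Y=M_0,\qquad \Sigma=\varphi^{-1}(M_0)\subset X,\qquad X^*=\Hom_B(X,B).
\]
For every family, $\varphi+\psi_t$ induces the same isomorphism $(X/\Sigma)[t]\simeq (M/Y)[t]$. Hence
\begin{equation}\label{restrict}
\rho(\Sigma)>\rho(Y),\qquad C(\Psi)\simeq Y[t]/(\varphi+\psi_t)(\Sigma[t]).
\end{equation}
For a $B$-module $N$ we write $N_Q=Q\ot_BN$ and $\bar N=\bar Q\ot_BN$. Both functors are exact. Note that $x\mapsto\lambda(x)y$ belongs to $H$ for all $\lambda\in X^*$ and $y\in Y$.

\begin{lemma}\label{generic}
For every $s\ge1$ there is a family $\Psi_0$ with the following property. If $\Psi\supset\Psi_0$ has $n$ members, then every irreducible closed subset $V\subset\bar F^n$ of codimension $<s$ contains a point $\tau$ such that $\psi_\tau\colon\bar\Sigma\to\bar Y$ is surjective.
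\end{lemma}

\begin{proof}
Let $0=\Sigma_0\subset\dots\subset\Sigma_a=\bar\Sigma$ be a composition series, and choose $x_i\in\Sigma_i\setminus\Sigma_{i-1}$. There are $\bar Q$-linear maps $\lambda_i\colon\bar X\to\bar Q$ with $\lambda_i(\Sigma_{i-1})=0$ and $q_i=\lambda_i(x_i)\ne0$. Clearing right denominators, we may assume that the $\lambda_i$ lie in the $\bar F$-span of $X^*$.

Choose an $s$-dimensional $\bar F$-subspace $\Delta_0\subset\Delta$, and a regular element $c\in B$ such that $\Theta=\Mat_g(\Delta_0)c$ lies in the $\bar F$-span of $B$. Let $S=\Delta^g$ be the simple $\bar Q$-module. Then
\begin{equation}\label{large}
\dim_{\bar F}q\Theta v\ge s\qquad\text{for all }0\ne q\in\bar Q\text{ and }0\ne v\in S.
\end{equation}
Indeed, let $q_{\alpha\beta}\ne0$ and $(cv)_\gamma\ne0$. For $u\in\Delta_0$ the $\alpha$th coordinate of $q(uE_{\beta\gamma})cv$ is $q_{\alpha\beta}\,u\,(cv)_\gamma$, which is an injective function of $u$.

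Let $y_1,\dots,y_r$ generate $Y$. Let $W_i\subset\Hom_{\bar Q}(\bar X,\bar Y)$ be the finite-dimensional $\bar F$-space spanned by the maps $x\mapsto\lambda_i(x)by_j$ with $b\in\Theta$. These maps are $\bar F$-linear combinations of elements of $H$, so we can choose a family $\Psi_0$ whose $\bar F$-span contains all the $W_i$.

Let $\Psi$ and $V$ be as in the statement. Choose linear maps $W_i\to\bar F^n$, $w\mapsto\tilde w$, with $\psi_{\tilde w}=w$. The preimage $V_0$ of $V$ under the linear surjection
\[
\bar F^n\times W_1\times\dots\times W_a\to\bar F^n,\qquad(\tau,w_1,\dots,w_a)\mapsto\tau+\textstyle\sum_i\tilde w_i,
\]
is irreducible of codimension $<s$. We will find a point of $V_0$ for which $\chi=\psi_\tau+w_1+\dots+w_a$ maps $\bar\Sigma$ onto $\bar Y$. Observe that $Y_i=\chi(\Sigma_i)$ depends only on $\tau,w_1,\dots,w_i$.

Choose any $\tau$ in the projection of $V_0$, and a component $V_1$ of the fibre over it. Suppose inductively that $\tau,w_1,\dots,w_{i-1}$ have been chosen, together with an irreducible closed subset $V_i\subset W_i\times\dots\times W_a$ of codimension $<s$ in the fibre of $V_0$ over them.

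If $Y_{i-1}\ne\bar Y$, pick a surjection $\pi\colon\bar Y\to S$ killing $Y_{i-1}$. Some $\pi(y_j)$ is non-zero, so by \eqref{large} the linear map $w\mapsto\pi(w(x_i))$ on $W_i$ has rank $\ge s$. The $w_i$ with $\pi(\chi(x_i))=0$ therefore lie in an affine subspace of codimension $\ge s$. The projection of $V_i$ to $W_i$ is not contained in such a subspace. We choose $w_i$ in the projection and outside the subspace, and then $Y_i\ne Y_{i-1}$. If $Y_{i-1}=\bar Y$, we choose any $w_i$ in the projection. In both cases a component $V_{i+1}$ of the fibre of $V_i$ over $w_i$ again has codimension $<s$.

The $Y_i$ increase strictly until they reach $\bar Y$. Since $a$ exceeds the length of $\bar Y$, we have $Y_a=\bar Y$.
\end{proof}

The next lemma produces many relations among the values of $\psi_t$. It is the only place where the strict inequality $\rho(\Sigma)>\rho(Y)$ is needed.

\begin{lemma}\label{syz}
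For every $s\ge1$ there is a family $\Psi_0$ with the following property. Let $\Psi\supset\Psi_0$ have variables $t$, and let $\theta_1,\dots,\theta_l$ be further elements of $H$ with variables $u=(u_1,\dots,u_l)$, where $l\ge0$. Put
\[
K=\ker\big(\psi_t+\textstyle\sum_iu_i\theta_i\colon\Sigma[t,u]\to Y[t,u]\big),
\]
and let $K^0\subset\Sigma[t]$ be the image of $K$ under $u\mapsto0$. Let $\ft$ be the two-sided ideal of $B[t]$ generated by all $\lambda(\sigma)$ with $\lambda\in X^*$ and $\sigma\in K^0$. Then $\ft\supset\fb J$ for a non-zero ideal $J$ of $B$ and a homogeneous ideal $\fb\subset k[t]$ of height $\ge s$.
\end{lemma}

\begin{proof}
By Lemma \ref{centre} the transcendence degree $s_0$ of $F/k$ is finite. Take $\Psi_0$ from Lemma \ref{generic} for the number $s+s_0$.

Since $Q$ is central simple over $F$, the ideal of $Q[t,u]$ generated by the $\lambda(\sigma)$ with $\sigma\in K$ has the form $Q\ot_F\fc'$ for a homogeneous ideal $\fc'\subset F[t,u]$. Let $\fc\subset F[t]$ be its image under $u\mapsto0$. Then $\ft$ generates the ideal $Q\ot_F\fc$ of $Q[t]$.

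We claim that $\psi_\tau\colon\bar\Sigma\to\bar Y$ is not surjective at any zero $\tau\in\bar F^n$ of $\fc$. Let $\fn\subset F[t,u]$ be the maximal ideal of the point $(\tau,0)$, and let $\Omega$ be its residue field, a finite extension of $F$. Then $\fc'\subset\fn$. As $X$ is projective and $\Sigma_Q$ is a direct summand of $X_Q$, this gives
\begin{equation}\label{inside}
K_Q\subset\fn\,\Sigma_Q[t,u].
\end{equation}
Let $U\simeq\Sigma_Q[t,u]/K_Q$ be the image of $\Sigma_Q[t,u]$ in $Y_Q[t,u]$, and let $D$ be the cokernel. Suppose that $\psi_\tau$ is surjective. Then $D=\fn D$. The ideal $\fn Q[t,u]$ is generated by central elements of a noetherian ring, so it has the Artin--Rees property \cite[\S4.2]{MR}. It follows that $D'=\fn D'$ for every submodule $D'$ of a finite power of $D$. Now $\operatorname{Tor}_1^{F[t,u]}(\Omega,D)$ is a subquotient of such a power and is killed by $\fn$, so it vanishes. Hence $U/\fn U\simeq Y_Q\ot_F\Omega$. On the other hand $U/\fn U\simeq\Sigma_Q\ot_F\Omega$ by \eqref{inside}. These two $Q$-modules have different lengths by \eqref{restrict}. The claim follows.

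By Lemma \ref{generic} we now have $\dim F[t]/\fc\le n-s-s_0$, unless $\fc$ is the unit ideal. Put $\fb=\fc\cap k[t]$. Every minimal prime over $\fb$ is the contraction of a prime containing $\fc$. Comparing transcendence degrees over $k$, we see that $\fb$ has height $\ge s$.

Finally, $Q[t]$ is an Ore localization of the noetherian ring $B[t]$, so the left ideal $Q\ft$ is two-sided \cite[2.1.16]{MR}. It thus contains $\fb$. There is a regular element $c\in B$ with $cf\in\ft$ for all $f$ in a finite generating set of $\fb$, and we take $J=BcB$.
\end{proof}

\section{Raising the codimension}

We keep the Setting \ref{setting}. For a family $\Psi$ we abbreviate $L_\mu(\Psi)=L_\mu\big(\psi_t(\Sigma[t])\big)\subset Y$.

Let $\Psi'$ arise from $\Psi$ by appending members, whose variables are placed last, and let $t'$ denote all its variables. If $\sigma\in\Sigma[t]$ is homogeneous, then $(\varphi+\psi'_{t'})(\sigma)$ differs from $\psi_t(\sigma)$ by terms which either have lower degree, or have the same degree and involve a new variable. By our choice of order, such terms are smaller than every monomial of $\psi_t(\sigma)$. Hence, for every monomial $\mu$ in $t$,
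\begin{equation}\label{mono}
L_\mu(\Psi)\subset L_\mu(\Psi')\quad\text{and}\quad L_\mu(\Psi)\subset L_\mu\big((\varphi+\psi'_{t'})(\Sigma[t'])\big).\tag{$*$}
\end{equation}

\begin{lemma}\label{block}
Let $s$ and $\Psi_0$ be as in Lemma \ref{syz}, and let $\Psi\supset\Psi_0$ have variables $t$. One can append a block $\theta_1,\dots,\theta_L$, with variables $u_1,\dots,u_L$, such that the resulting family $\Psi'$ has the following property. There are a non-zero ideal $J$ of $B$ and a monomial ideal $\fm\subset k[t]$ of height $\ge s$ with
\[
JY\subset L_{u_1\cdots u_L\,\nu}(\Psi')\qquad\text{for all monomials }\nu\in\fm.
\]
\end{lemma}

\begin{proof}
Suppose that $\theta_1,\dots,\theta_{l-1}$ have been chosen. Let $K_l\subset\Sigma[t,u_1,\dots,u_{l-1}]$ be the kernel of $\psi_t+\sum_{i<l}u_i\theta_i$, and let $K_l^0\subset\Sigma[t]$ be its image under $u\mapsto0$. These are graded modules. Put
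\[
P_{l-1}=\textstyle\sum_{i<l}\theta_i(K_i^0)\subset Y[t].
\]
If some $\theta\in H$ satisfies $\theta(K_l^0)\not\subset P_{l-1}$, we take it as $\theta_l$. Otherwise we stop and put $L=l-1$. The process does stop, because $Y[t]$ is noetherian.

The $B[t]$-module $P=P_L$ contains $\theta(K_{L+1}^0)$ for all $\theta\in H$. In particular it contains $\lambda(\sigma)Y$ for all $\lambda\in X^*$ and $\sigma\in K_{L+1}^0$. By Lemma \ref{syz} we get $P\supset\fb JY$. Let $\fm$ be the ideal of leading monomials of $\fb$. It has the same height as $\fb$, and $JY\subset L_\nu(P)$ for all monomials $\nu\in\fm$. Put $\pi=u_1\cdots u_L$. It remains to show $L_\nu(P)\subset L_{\pi\nu}(\Psi')$.

Let $p\in P$ be homogeneous with leading term $y\nu$. Write $p=\sum_l\theta_l(\sigma_l|_{u=0})$, with $\sigma_l\in K_l$ homogeneous of the same degree as $p$. The map $\psi_t+\sum_iu_i\theta_i$ sends $\sum_l(\pi/u_l)\sigma_l$ to
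\[
\sum_l\pi\,\theta_l(\sigma_l)+\sum_{l<i}(\pi/u_l)\,u_i\,\theta_i(\sigma_l).
\]
All monomials occurring here have the degree of $\pi\nu$. The first sum consists of $\pi p$ and of terms whose monomials are $\pi$ times a monomial involving some $u_j$. These are smaller than $\pi\nu$. In the summand $(l,i)$ of the second sum, $u_i$ has exponent $2$ and all later variables have exponent $1$, because $\sigma_l$ involves only $t,u_1,\dots,u_{l-1}$. These monomials are smaller than $\pi\nu$ as well. So the leading term is $y\pi\nu$.
\end{proof}

\begin{proposition}\label{nonPI}
In the Setting \ref{setting} there are a non-zero ideal $J$ of $B$ and a family $\Psi_1$ such that, for all $\Psi\supset\Psi_1$, the ideal $J$ annihilates every simple quotient of $C(\Psi)(t)$.
\end{proposition}

\begin{proof}
Put $s=\Kdim B+1$. Starting from the family $\Psi_0$ of Lemma \ref{syz}, apply Lemma \ref{block} $s$ times in succession, and call the result $\Psi_1$. Step $j$ gives an ideal $J_j\neq 0$, a monomial ideal $\fm_j$ of height $\ge s$, and the product $\pi_j$ of the variables of the $j$th block. The ideal $J=J_1\cdots J_s$ is non-zero since $B$ is prime.

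Let $\Psi\supset\Psi_1$, numbered so that $\Psi_1$ comes first, and let $t$ denote all its variables. Put $\fm=\sum_j\pi_j\fm_jk[t]$. By \eqref{mono},
\[
JY\subset L_\mu\big((\varphi+\psi_t)(\Sigma[t])\big)\qquad\text{for all monomials }\mu\in\fm.
\]
Consider any set of fewer than $s$ variables. It misses one of the $s$ disjoint blocks, say the $j$th, and $\fm_j$ contains a monomial $\nu$ involving none of these variables. So $\pi_j\nu\in\fm$ does not lie in the ideal they generate. Since the minimal primes of a monomial ideal are generated by variables, $\fm$ has height $\ge s$. We conclude by \eqref{restrict} and Lemma \ref{criterion}.
\end{proof}

\section{Proof of the main theorem}

\subsection{Setting and plan of the proof}
We return to an arbitrary admissible algebra $A$, with data as in the Main Theorem. Call an ideal $\fa$ of $A$ {\em good} if there is a family $\Psi_\fa$ such that, for all $\Psi\supset\Psi_\fa$, no simple quotient of $C(\Psi)(t)$ is annihilated by $\fa$. The ideal $A$ is good. We will show that all ideals are good, and then specialize the variables.

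\begin{proposition}\label{good}
Every ideal of $A$ is good.
\end{proposition}

\begin{proof}
Otherwise let $\pp$ be maximal among the ideals which are not good. Suppose that $\fa_1\fa_2\subset\pp$ for ideals $\fa_i\supsetneq\pp$. A simple $A\ot_kk(t)$-module annihilated by $\pp$ is annihilated by $\fa_1$ or by $\fa_2$. Joining the families $\Psi_{\fa_1}$ and $\Psi_{\fa_2}$ then shows that $\pp$ is good, which it is not. So $\pp$ is prime.

If $M_0\subset\pp M$, then $C(\Psi)=\pp C(\Psi)$ for all $\Psi$, and $\pp$ is good. Hence $M_0\not\subset\pp M$, and hypothesis (i) or (ii) applies to $\pp$.

Put $B=A/\pp$. The module $C(\Psi)/\pp C(\Psi)$ is the cokernel attached in \ref{fam} to the $B$-modules $X/\pp X$, $M/\pp M$ and $(M_0+\pp M)/\pp M$. Since $X$ is projective, every family for these data lifts to a family in $H$. By Proposition \ref{PI} or \ref{nonPI} there are thus an ideal $\fa\supsetneq\pp$ and a family $\Psi_1$ with the following property: for $\Psi\supset\Psi_1$, every simple quotient of $C(\Psi)(t)$ annihilated by $\pp$ is annihilated by $\fa$. But $\fa$ is good. Joining $\Psi_1$ and $\Psi_\fa$ shows that $\pp$ is good, a contradiction.
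\end{proof}

\subsection{Final step}
Since the zero ideal is good, there is a family $\Psi$ such that $C(\Psi)(t)$ has no simple quotient. Being finitely generated, this module is zero. So $C(\Psi)$ is annihilated by some $0\ne f\in k[t]$. As $k$ is infinite, there is $\tau\in k^n$ with $f(\tau)\ne0$. Then $\varphi+\sum_i\tau_i\psi_i$ has zero cokernel. \qed

\section{Consequences for modules and unimodular columns}

In this section $A$ is admissible. A column $(a_1,\dots,a_n)^{\rm T}$ is {\em unimodular} if $\sum_iAa_i=A$. It is {\em elementary} if it lies in the orbit of the first basis vector under the group $\E_n(A)$ generated by the elementary matrices. We write $\sr(A)$ for the stable rank.

\begin{corollary}\label{classical}
Let $r\ge1$ be an integer such that $r\ge\delta(\pp)/m(\pp)$ for all PI primes $\pp$.
\begin{enumerate}
\item[\rm (a)] A finitely generated module $M$ is generated by $n$ elements, provided that $n\ge\rho_\pp(M)+\delta(\pp)/m(\pp)$ for the PI primes, and $n>\rho_\pp(M)$ for the other primes, with $M\ne\pp M$.
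\item[\rm (b)] Let $P$ be finitely generated projective with $\rho_\pp(P)\ge r+1$ for all $\pp$. Then $P$ has a direct summand isomorphic to $A$, and $P\oplus A\simeq P'\oplus A$ implies $P\simeq P'$.
\item[\rm (c)] $\sr(A)\le r+1$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a) apply the Main Theorem with $X=A^n$ and $M_0=M$. For the first part of (b) take $X=P$ and $M_0=M=A$.

For the second part, $P'$ is the kernel of a surjection $P\oplus A\to A$, $(x,b)\mapsto\varphi(x)+ba$. The Main Theorem with $M_0=Aa$, together with the projectivity of $P$, gives $\beta\colon P\to A$ such that $\varphi'(x)=\varphi(x)+\beta(x)a$ is surjective. Choose $x_0$ with $\varphi'(x_0)=1-a$. Composing with the automorphisms $(x,b)\mapsto(x,b+\beta(x))$ and $(x,b)\mapsto(x+bx_0,b)$ turns our surjection into $(x,b)\mapsto\varphi'(x)+b$. Its kernel is isomorphic to $P$.

For (c), given a unimodular column of length $n\ge r+2$, take $X=A^{n-1}$, $M=A$, $\varphi(e_i)=a_i$ and $M_0=Aa_n$.
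\end{proof}

\begin{remark}\label{sharp}
The algebra $\Mat_m(\mathbb R[x_1,\dots,x_\delta])$ has stable rank $1+\lceil\delta/m\rceil$ by \cite{Va}, so the term $\delta/m$ in (ii) is the right one. Equality cannot be allowed in (i): take $M_0=M=A$ the first Weyl algebra in characteristic $0$, and $X$ a non-free projective module of rank one.
\end{remark}

\begin{corollary}\label{reduction}
Let $I$ be an ideal of $A$ contained in every PI prime $\pp$ with $\delta(\pp)>m(\pp)$. A unimodular column of length $n\ge3$ over $A$ is elementary if and only if its image over $A/I$ is elementary.
\end{corollary}

The primes in question have $m(\pp)<\Kdim A$. So if $I$ is their intersection, then $A/I$ satisfies a polynomial identity.

\begin{proof}
Suppose that the image is elementary. Since $\E_n(A)\to\E_n(A/I)$ is surjective, we may assume $a_1\equiv1\bmod I$. The module $A/\sum_{i<n}Aa_i$ is generated by $a_n$ and equals its product with $I$. Hence $\sum_{i<n}Aa_i+Ia_n=A$.

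We apply the Main Theorem with $X=A^{n-1}$, $M=A$ and $M_0=Ia_n$. A prime $\pp$ not containing $M_0$ does not contain $I$, so it is either not PI or satisfies $\delta(\pp)/m(\pp)\le1\le n-2$. We obtain $f_i\in I$ such that the elements $a_i+f_ia_n$, $i<n$, generate $A$ as a left ideal. A column with a proper unimodular subcolumn is elementary. The converse is clear.
\end{proof}

\begin{example}
Let $k$ be algebraically closed, and let $A=\mathcal O_q(\mathrm{SL}_N)$ with $q$ not a root of unity. This algebra is admissible (see \cite[\S II.7]{BG}), and its prime quotients are domains \cite{GL}. Its finite-dimensional simple modules are therefore one-dimensional, so by \ref{adm} all its PI primes contain the commutator ideal $I$. The defining relations show that $A/I$ is the Laurent polynomial ring in $N-1$ of the diagonal entries. By Suslin's theorem \cite{Su} and Corollary \ref{reduction}, all unimodular columns of length $\ge3$ over $A$ are elementary. In particular, stably free $A$-modules of rank $\ge2$ are free.
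\end{example}

\section{Group algebras and conjugacy}

A twisted group algebra of a poly-(infinite cyclic) group is an iterated skew Laurent extension of $k$. So it is a noetherian domain, and its finitely generated projective modules are stably free \cite[Ch.~12]{MR}. If all unimodular columns of length $\ge3$ over such an algebra are elementary, then all these modules of rank $\ge2$ are free.

\begin{corollary}\label{polycyclic}
Let $G$ be polycyclic-by-finite, and let $b$ be the largest rank of the abelianization of a subgroup of finite index. Then $\sr(kG)\le\max\{2,b+1\}$.
\end{corollary}

\begin{proof}
Let $\pp$ be a PI prime. The image of $G$ in $Q_\pp$ is an absolutely irreducible, virtually solvable linear group. It is therefore virtually abelian, by the theorems of Mal'cev and Clifford. So $kG/\pp$ is a finite module over a quotient of $k[G_0/[G_0,G_0]]$ for some subgroup $G_0$ of finite index. Comparing Gelfand--Kirillov dimensions gives $\delta(\pp)\le b$. Now use Corollary \ref{classical}(c).
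\end{proof}

For instance, let $G=\ZZ^n\rtimes_\sigma\ZZ$, where no eigenvalue of $\sigma$ is a root of unity. Then $b=1$, so finitely generated projective $kG$-modules of rank $\ge2$ are free, whatever the value of $n$. For nilpotent groups $b$ can be large, and we use Corollary \ref{reduction} instead. The fgc input is the following theorem of Stavrova.

\begin{theorem}[{\cite[\S1]{Sta}}]\label{stavrova}
Let $k'$ be a field of characteristic $0$, and let $\mathbf G$ be a reductive group scheme over $R=k'[z_1^{\pm1},\dots,z_n^{\pm1}]$.
\begin{enumerate}
\item[\rm (a)] If $\mathbf G$ has isotropic rank $\ge1$, then $H^1_{Zar}(R,\mathbf G)=1$.
\item[\rm (b)] If $\mathbf G$ has isotropic rank $\ge2$, then an element of $\mathbf G(R)$ which lies in the elementary subgroup over $k'((z_1))\cdots((z_n))$ lies in the elementary subgroup over $R$.
\end{enumerate}
\end{theorem}

Here isotropic rank $\ge i$ means that all non-trivial semisimple quotients of $\mathbf G$ contain a split torus of rank $i$.

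\begin{lemma}\label{fgc}
Assume that $k$ has characteristic $0$. Let $\scD$ be a $k$-algebra graded by a free abelian group of finite rank, with finite-dimensional components, in which all non-zero homogeneous elements are invertible. Assume that $\scD$ is fgc. Then for all $r\geq 1$ the unimodular columns of length $\ge3$ over $\Mat_r(\scD)$ are elementary.
\end{lemma}

\begin{proof}
The centre $R$ of $\scD$ is a Laurent polynomial ring over a finite extension $k'$ of $k$, and $\scD$ is an Azumaya algebra over $R$ \cite[Prop.~5.1]{HW}. Let $v$ be a unimodular column of length $N\ge3$ over $\scD$. The kernel $P$ of the associated surjection $\scD^N\to\scD$ is stably free. It is therefore free over each of the semilocal rings $\scD_{\mathfrak q}$, $\mathfrak q\in\operatorname{Spec}R$. So $P$ defines a Zariski torsor under $\mathbf{GL}_{N-1}(\scD)$, and $P$ is free by Theorem \ref{stavrova}(a). Thus $v$ is the first column of some $g\in\GL_N(\scD)$.

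The ring $\scD$ is an iterated skew Laurent extension of a division ring, so $K_1(\scD)$ is generated by units \cite{FH}. Multiplying the last column of $g$ by a unit, we may assume that $g$ is trivial in $K_1(\scD)$. Then $g$ is elementary over the central simple algebra $\scD\ot_Rk'((z_1))\cdots((z_n))$, by the theory of the Dieudonn\'e determinant. By Theorem \ref{stavrova}(b) we get $g\in\E_N(\scD)$. This settles the case $r=1$.

A unimodular column of length $N\ge3$ over $\Mat_r(\scD)$ is a left invertible $Nr\times r$ matrix over $\scD$. We bring it to standard form one column at a time, applying the case $r=1$ in the lengths $Nr,\dots,Nr-r+1$, all of which are $\ge3$. Since $\E_{Nr}(\scD)=\E_N(\Mat_r(\scD))$, the lemma follows.
\end{proof}

\begin{theorem}\label{nilpotent}
Let $k$ have characteristic $0$, and let $A$ be a twisted group algebra over $k$ of a finitely generated torsion-free nilpotent group $G$. Then all unimodular columns of length $\ge3$ over $A$ are elementary, and all finitely generated projective $A$-modules of rank $\ge2$ are free.
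\end{theorem}

\begin{proof}
The basis elements corresponding to a finite generating set of $G$ generate a nilpotent subgroup $\Gamma\subset A^\times$, say of class $c$, which spans $A$. So $A$ is a quotient of $k\Gamma$ and is admissible. Put $d=\Kdim A$ and $e=(d!)^c$.

Let $\pp$ be a PI prime with $m=m(\pp)\le d$, and let $Z_1\subset Z_2\subset\cdots$ be the upper central series of the image $\Gamma_\pp$ of $\Gamma$ in $Q_\pp$. The group $Z_1$ is central in $Q_\pp$. For $x\in Z_2$ and $y\in\Gamma_\pp$ the group commutator $[x,y]$ is thus a central element of reduced norm $1$, whence $[x^m,y]=[x,y]^m=1$. So $Z_2/Z_1$ has exponent dividing $m$. The congruence $[x^m,y]\equiv[x,y]^m \bmod Z_{i-1}$ for $x\in Z_{i+1}$ gives the same for all $Z_{i+1}/Z_i$, by induction. Therefore the subgroup $\Gamma^e$ generated by the $e$th powers is central modulo $\pp$.

Let $\Gamma_0=[\Gamma^e,\Gamma]$, and let $I$ be the ideal of $A$ generated by the $x-1$ with $x\in\Gamma_0$. We have just seen that $I$ satisfies the hypothesis of Corollary \ref{reduction}. It thus suffices to prove the statement about columns for $A/I$.

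If $\Gamma_0$ contains a scalar $\ne1$, then $A/I=0$. Otherwise $\Gamma_0$ embeds in $G$, and $A/I$ is a twisted group algebra of $G_1=G/\Gamma_0$. Since $\Gamma^e$ has finite index in $\Gamma$, the algebra $A/I$ is fgc and the centre of $G_1$ has finite index. By Schur's theorem $[G_1,G_1]$ is finite. So $G_1$ has a finite normal subgroup $T$ with $G_1/T$ free abelian.

We grade $A/I$ by $G_1/T$. Each component contains a unit, and the component of degree $0$ is a twisted group algebra of $T$, which is semisimple by Maschke's theorem. Hence $A/I$ is graded semisimple. By the graded Wedderburn theorem it is a finite product of rings $\Mat_r(\scD)$ with $\scD$ as in Lemma \ref{fgc}. That lemma finishes the proof.
\end{proof}

We end with the conjugacy problem from which we started. The {\em rank} of an idempotent of $\Mat_\ell(A)$ is the rank of its image in $A^\ell$.

\begin{corollary}\label{conj}
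Let $A$ be as in Theorem \ref{nilpotent}, and let $\mathcal O$ be a complete orthogonal system of non-zero idempotents in $\Mat_\ell(A)$.
\begin{enumerate}
\item[\rm (a)] The system $\mathcal O$ has at most $\ell$ members and can be refined to a system with exactly $\ell$ members.
\item[\rm (b)] It is conjugate under $\GL_\ell(A)$ to a system of diagonal matrices if and only if its members of rank one have free images. In particular, if no member has rank one, then the $\operatorname{ad}$-diagonalizable algebra of derivations of $\lsl_\ell(A)$ defined by $\mathcal O$ is conjugate to a diagonal one.
\end{enumerate}
\end{corollary}

\begin{proof}
The system corresponds to a decomposition of $A^\ell$ into projective modules whose ranks are positive and add up to $\ell$. By Theorem \ref{nilpotent} the summands of rank $\ge2$ are free, which gives (a). Since $A$ is a domain, diagonal idempotents have free images. Conversely, if all summands are free, their bases together form a basis of $A^\ell$ in which $\mathcal O$ is diagonal.
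\end{proof}

\begin{thebibliography}{AMP}

\bibitem[AMP]{AMP} C.~Albert, J.~Moser and M.~Philipp, {\it Stafford's conjecture on cyclicity of torsion modules}, arXiv:2611.24577.

\bibitem[Ar1]{Ar1} V.~A.~Artamonov, {\it Projective modules over quantum polynomial algebras}, Russian Acad. Sci. Sb. Math. {\bf 82} (1995), 261--269.

\bibitem[Ar2]{Ar2} V.~A.~Artamonov, {\it Serre's quantum problem}, Russian Math. Surveys {\bf 53} (1998), 657--730.

\bibitem[Ba]{Ba} H.~Bass, {\it Algebraic $K$-theory}, Benjamin, New York, 1968.

\bibitem[BG]{BG} K.~A.~Brown and K.~R.~Goodearl, {\it Lectures on algebraic quantum groups}, Birkh\"auser, Basel, 2002.

\bibitem[BLS]{BLS} K.~A.~Brown, T.~H.~Lenagan and J.~T.~Stafford, {\it $K$-theory and stable structure of some Noetherian group rings}, Proc. London Math. Soc. (3) {\bf 42} (1981), 193--230.

\bibitem[CNP]{CNP} V.~Chernousov, E.~Neher and A.~Pianzola, {\it On conjugacy of Cartan subalgebras in non-fgc Lie tori}, Transform. Groups {\bf 21} (2016), 1003--1037.

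\bibitem[EE]{EE} D.~Eisenbud and E.~G.~Evans, {\it Generating modules efficiently: theorems from algebraic $K$-theory}, J. Algebra {\bf 27} (1973), 278--305.

\bibitem[FH]{FH} F.~T.~Farrell and W.-C.~Hsiang, {\it A formula for $K_1R_\alpha[T]$}, Proc. Sympos. Pure Math. {\bf 17} (1970), 192--218.

\bibitem[GL]{GL} K.~R.~Goodearl and E.~S.~Letzter, {\it Prime factor algebras of the coordinate ring of quantum matrices}, Proc. Amer. Math. Soc. {\bf 121} (1994), 1017--1025.

\bibitem[HW]{HW} Y.-S.~Hwang and A.~R.~Wadsworth, {\it Correspondences between valued division algebras and graded division algebras}, J. Algebra {\bf 220} (1999), 73--114.

\bibitem[MR]{MR} J.~C.~McConnell and J.~C.~Robson, {\it Noncommutative Noetherian rings}, Grad. Stud. Math. {\bf 30}, Amer. Math. Soc., 2001.

\bibitem[St1]{St1} J.~T.~Stafford, {\it Module structure of Weyl algebras}, J. London Math. Soc. (2) {\bf 18} (1978), 429--442.

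\bibitem[St2]{St2} J.~T.~Stafford, {\it Generating modules efficiently: algebraic $K$-theory for noncommutative Noetherian rings}, J. Algebra {\bf 69} (1981), 312--346.

\bibitem[St3]{St3} J.~T.~Stafford, {\it Stably free, projective right ideals}, Compositio Math. {\bf 54} (1985), 63--78.

\bibitem[Sta]{Sta} A.~Stavrova, {\it Torsors of isotropic reductive groups over Laurent polynomials}, Doc. Math. {\bf 26} (2021), 661--673; arXiv:1909.01984.

\bibitem[Su]{Su} A.~A.~Suslin, {\it On the structure of the special linear group over polynomial rings}, Math. USSR-Izv. {\bf 11} (1977), 221--238.

\bibitem[Va]{Va} L.~N.~Vaserstein, {\it Stable rank of rings and dimensionality of topological spaces}, Funct. Anal. Appl. {\bf 5} (1971), 102--110.

\bibitem[Wa]{Wa} R.~B.~Warfield, {\it The number of generators of a module over a fully bounded ring}, J. Algebra {\bf 66} (1980), 425--447.

\end{thebibliography}

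\end{document}
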